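\documentclass{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\l}{\lambda}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\newcommand{\bp}{\bar\partial}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}
\title[Ill-posedness for quasilinear NLW]{Ill-posedness for quasilinear NLW above the semilinear threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the scalar quasilinear wave equation $\Box u=\p_1^2(u^2)$ in $4+1$ dimensions is ill-posed in $H^s$ for $2<s<1+\frac{\sqrt7}2$. This goes past the exponent $\frac94$ of the semilinear problem on a flat or curved background. In $5+1$ and $6+1$ dimensions we obtain ill-posedness strictly above scaling. The proof uses a rough wave to generate a periodic system of lenses, which cancels the diffraction of a beam of much higher frequency until the beam breaks.
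\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the least Sobolev regularity at which a quasilinear wave equation can be solved in space dimension $n\geq4$. The question is best seen by comparing three problems in $\R^{n+1}$,
\begin{align}
\Box u&=q^{ij}(u)\,\p_iu\,\p_ju,\label{sem}\\
g^{ij}(t,x)\,\p_i\p_ju&=q^{ij}(u)\,\p_iu\,\p_ju,\label{cur}\\
g^{ij}(u)\,\p_i\p_ju&=q^{ij}(u)\,\p_iu\,\p_ju.\label{qua}
\end{align}
Here $\Box=\p_t^2-\Delta$, the metric $g$ is Lorentzian, and the Cauchy data $u[0]=(u(0),\p_tu(0))$ belong to $\cH^s=H^s\times H^{s-1}$.

For \eqref{sem}, local well-posedness holds when
\begin{equation}
s>\max\Big\{\frac n2,\ \frac{n+5}4\Big\};
\label{semthr}
\end{equation}
see Foschi-Klainerman \cite{FK} for $n=4$ and Tataru \cite{T5} for $n\geq5$. The first exponent is dictated by scaling. The second is dictated by waves concentrating on a light ray, as in the examples of Lindblad \cite{L1}. Geba and Tataru \cite{GT} showed that for $n=4$ the range $s>\frac94$ persists for \eqref{cur}, provided that $\p^2g\in L^2L^\infty$. They proposed this as a step toward finding the threshold for \eqref{qua} in higher dimensions.

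For \eqref{qua}, following work of Bahouri-Chemin \cite{BC}, Tataru \cite{T3} and Klainerman-Rodnianski \cite{KR}, Smith and Tataru \cite{ST} proved well-posedness for $s>\frac74$ if $n=2$ and for $s>\frac{n+1}2$ if $n=3,4,5$. The result in \cite{T3} gives $s>\frac n2+\frac23$ for $n\geq 6$. In dimensions two and three the Smith-Tataru range is exactly \eqref{semthr}, and it is sharp; see Lindblad \cite{L2}, Ohlmann \cite{O}, and also An-Chen-Yin \cite{ACY} for systems. For $n\geq4$ there is a gap. As far as we know, the only obstructions found so far are the two semilinear ones. For radial solutions C.~Wang \cite{W} has reached the full range $s>\frac n2$.

It is thus natural to ask whether \eqref{qua} is always well-posed in the range \eqref{semthr}. We show that it is not. Write $x=(x_1,z)\in\R\times\R^d$, with $d=n-1$, and consider the real scalar equation
\begin{equation}
\Box u=\p_1^2(u^2).
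\label{eq}
\end{equation}
This is \eqref{qua} with principal part $\p_t^2-(1+2u)\p_1^2-\Delta_z$ and right hand side $2(\p_1u)^2$. For $s>\frac n2$, by an \emph{$\cH^s$ solution} on $[0,T]$ we mean any solution in the sense of distributions with $u[\cdot]\in L^\infty(0,T;\cH^s)$. Such a solution is weakly continuous in $\cH^s$, so its data are well defined. Set
\[
s_n=\frac{n+\sqrt{(n-2)^2+24}}4.
\]

\begin{theorem}\label{main}
Let $n\in\{4,5,6\}$ and $\frac n2<s<s_n$.

a) For each $\epsilon>0$ there are data $u[0]\in C_0^\infty\times C_0^\infty$ with $\|u[0]\|_{\cH^s}\leq\epsilon$ for which \eqref{eq} has no $\cH^s$ solution on $[0,\epsilon]$ satisfying
\[
\|u[\cdot]\|_{L^\infty(0,\epsilon;\cH^s)}\leq\epsilon^{-1}.
\]

b) The data for which \eqref{eq} has an $\cH^s$ solution on some interval $[0,T]$, $T>0$, form a set of first category in $\cH^s$. In particular there are arbitrarily small data with no local solution.
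\end{theorem}

The exponents compare as follows.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c}
n&\text{semilinear threshold}&s_n\\ \hline
4&9/4&1+\sqrt7/2=2.322\ldots\\
5&5/2&(5+\sqrt{33})/4=2.686\ldots\\
6&3&(3+\sqrt{10})/2=3.081\ldots
\end{array}
\]
So for $n=4$ the result of \cite{GT} has no quasilinear counterpart, and for $n=5,6$ the scaling exponent cannot be approached. No uniqueness or extra regularity is assumed of the solutions. The formula for $s_n$ gives the sharp exponent $2$ when $n=3$ and the scaling exponent when $n=7$. We do not prove well-posedness above $s_n$, so the exact threshold is not determined here.

We now describe the construction. By scaling we may work on a long time interval $[0,R]$. The solution is a perturbation of a sum $U+v$. The background $U$ is essentially a free wave of unit frequency. It crosses the light ray $\{x_1=t,\ z=0\}$, and has a small amplitude $A$ near this ray at all times. Its norm is then about $AR^{\frac12}$. The self-interaction of $U$ produces a nonoscillating field of size $A^2$. We arrange that near the ray, up to a function of time, this field is
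\[
\tfrac12A^2K(At)z\cdot z,
\]
where $K$ is any prescribed periodic trace free diagonal matrix. On a beam $v$ which follows the ray at frequency $\l\gg A^{-1}$, this field acts as a sequence of lenses. We choose $K$ so that in each period the lenses undo the diffraction of the beam. Then $v$ follows the Burgers equation, and it breaks at time $R$ if its amplitude is $(R\l)^{-1}$. Without lenses the beam would need a width $(R/\l)^{\frac12}$, which leads to the exponent $\frac{n+5}4$. With lenses its width $\ell$ can be about $1$.

Several ingredients have antecedents. The use of one dimensional blow-up is Lindblad's \cite{L1,L2}, and norm inflation by a small dispersion limit is familiar from Christ-Colliander-Tao \cite{CCT}. Trapping of beams by a rough metric underlies the counterexamples to Strichartz estimates of Smith-Sogge \cite{SS} and Smith-Tataru \cite{ST2}. There the metric is prescribed, whereas here it has to be produced by the equation. Confinement by trace free lenses is the strong focusing principle of Courant-Livingston-Snyder \cite{CLS}, and our background is built from the focus wave modes of Brittingham \cite{B}. The stability estimate combines the relative entropy method of Dafermos \cite{D} and DiPerna \cite{DP}, the ghost weight of Alinhac \cite{Al}, and a normal form correction of the energy in the spirit of \cite{HITW,AIT}.

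We fix the parameters once and for all. Let $\sigma=s-\frac n2$. The condition $s<s_n$ is the same as $3(s-\frac32)<(2s-1)(1-\sigma)$. Since also $s>2$, we can choose $\beta$ with
\begin{equation}
\frac3{2s-1}<\beta<\min\Big\{1,\ \frac{1-\sigma}{s-\frac32}\Big\}.
\label{beta}
\end{equation}
Then $\beta>\beta_n$, where $\beta_4=\frac34$, $\beta_5=\frac23$, $\beta_6=\frac12$. We set
\[
c=\min\{2(\beta-\beta_n),\,1-\beta\},
\]
and for $0<c'\leq c/4$,
\[
A=R^{-\beta},\qquad \ell=R^{-c'},\qquad \l=A^{-1}\ell^{-2},\qquad \cN=R^{-1}\l^{-\frac32}\ell^{\frac d2}.
\]
Here $\cN$ will be the $L^2$ size of the beam. We have
\begin{equation}
A^2\leq A^2R^{2\beta_n-1}\leq R^{-1-c},\qquad R^{-1+c}\leq A,\qquad \l\leq R,\qquad \cN\geq R^{-3}.
\label{par1}
\end{equation}
By \eqref{beta} we can take $c'$ so small that, as $R\to\infty$,
\begin{equation}
AR^{\frac12}=o(\cN\l^s),\qquad \cN\l^s=o(R^{-\sigma}).
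\label{par2}
\end{equation}
The first relation says that the beam dominates the $\cH^s$ norm. The second says that after rescaling both the data and the time interval can be made small.

The parameter $R$ is always chosen last. The constants in $\lesssim$, $O(\cdot)$ and $o(\cdot)$ may depend on all the other choices.

The paper is organized as follows. In Section~\ref{slens} we design the lenses, and in Section~\ref{sback} we construct a background which produces them. The beam is added in Section~\ref{sbeam}. In Section~\ref{sen} we show that every solution with a bounded $H^s$ norm stays close to $U+v$. The last section contains the proof of Theorem~\ref{main}.

\section{Periodic lenses and the paraxial equation}\label{slens}

Let $K(T)=\diag(k_1,\dots,k_d)$ be a smooth real trace free matrix. We consider the equation
\begin{equation}
2\p_TG+\p_Y^{-1}\Delta_ZG+(K(T)Z\cdot Z)\,\p_YG=0,\qquad (Y,Z)\in\R\times\R^d.
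\label{parax}
\end{equation}
We work in the class $\mathcal S_0$ of real Schwartz functions whose Fourier transform in $Y$ has compact support in $\R\setminus\{0\}$. The propagator from time $0$ to time $T$ is denoted by $S(T)$.

At the $Y$ frequency $\eta$, \eqref{parax} is the Schr\"odinger equation with Hamiltonian $-\frac1{2\eta}\Delta_Z+\frac\eta2KZ\cdot Z$. Its rays solve $Z_j''+k_jZ_j=0$. We write the fundamental matrices of these equations as
\[
M_j(T)=\begin{pmatrix}a_j&b_j\\a_j'&b_j'\end{pmatrix},\qquad M_j(0)=I.
\]
For $K=0$ they are equal to $F(T)=\left(\begin{smallmatrix}1&T\\0&1\end{smallmatrix}\right)$.

A dilation in $Z$, together with complex conjugation if $\eta<0$, reduces the Schr\"odinger equation to the case $\eta=1$. Its propagator is then given by the metaplectic representation, see \cite[Chapter 4]{F}. We use three standard consequences.

(i) $S(T)$ is an $L^2$ isometry, commutes with $\p_Y$ and acts smoothly on $\mathcal S_0$.

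(ii) At each frequency $\eta$, the matrices $M_j(T)$ determine $S(T)$ up to a sign.

(iii) If all $a_j(T)\neq0$, then $S(T)$ maps $e^{i(\eta Y+\xi Z)}$ to a function of constant modulus $\prod|a_j(T)|^{-\frac12}$. Hence
\begin{equation}
\|S(T)f\|_{L^\infty}\lesssim\prod_j|a_j(T)|^{-\frac12}\,\|\hat f\|_{L^1}.
\label{meta}
\end{equation}

\begin{definition}
A \emph{block} of length $P$ is a trace free diagonal matrix $K\in C_0^\infty(0,P)$ which is not identically zero. Its \emph{transfer matrix} is $(M_j(P))_j\in SL_2(\R)^d$, and its \emph{cost} is
\[
\int_0^P\Big(1+\prod_j|a_j(T)|^{-\frac12}\Big)dT.
\]
\end{definition}

The first two steps of the next proof follow a familiar pattern from control theory on Lie groups, cf.\ \cite{JS}.

\begin{lemma}\label{control}
Every element of $SL_2(\R)^d$ is the transfer matrix of a block. If its components are upper triangular, then the block can be chosen with finite cost.
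\end{lemma}

\begin{proof}
{\bf Step 1.} We show that the map from blocks of length $P$ to transfer matrices is a submersion. A variation $\dot K$ produces
\begin{equation}
M_j(T)^{-1}\dot M_j(T)=\int_0^T\dot k_j\begin{pmatrix}a_jb_j&b_j^2\\-a_j^2&-a_jb_j\end{pmatrix}dT'.
\label{var}
\end{equation}
Suppose that at $T=P$ these do not span the Lie algebra. Then there are linear combinations $q_j$ of $a_j^2,a_jb_j,b_j^2$, not all trivial, with $\int\sum\dot k_jq_j=0$ for every trace free $\dot K$. So all the $q_j$ are equal to one function $q$, which solves
\[
q'''+4k_jq'+2k_j'q=0,\qquad j=1,\dots,d.
\]
Subtracting two of these equations we find that $(k_i-k_j)q^2$ is constant. The constant is zero since $K$ has compact support. As $K$ is trace free and nonzero, $q$ vanishes on an interval, and therefore everywhere. This contradicts the linear independence of $a_j^2,a_jb_j,b_j^2$.

{\bf Step 2.} Blocks can be concatenated, so by Step 1 the transfer matrices form an open semigroup $\Sigma$. Choose $\kappa_j$ with $\sum\kappa_j=0$ and $0<|\kappa_j|<2$. Concentrating $K$ near two points we approximate the matrices
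\[
F(1)\begin{pmatrix}1&0\\-\kappa_j&1\end{pmatrix}F(1)\begin{pmatrix}1&0\\\kappa_j&1\end{pmatrix},
\]
whose traces are $2-\kappa_j^2\in(-2,2)$. Thus $\Sigma$ has an element with all components elliptic. Being open, it has an element of finite order, and so it contains a neighborhood of the identity. Since $SL_2(\R)^d$ is connected, $\Sigma$ is the whole group.

{\bf Step 3.} Given an upper triangular target, we realize it by a block $K'$ followed by a short and small block $K''$. This is possible by Step 2. The final values of the $a_j$ are nonzero, so we may assume that the $a_j$ do not vanish on the interval of $K''$. The zeros of each $a_j$ are simple. Hence the cost is finite if no two of the $a_j$ have a common zero.

To achieve this, take $\varphi\in C_0^\infty$ with integral $1$, supported in an initial interval where $K'=0$. We vary $K'$ in the direction $\varphi\diag(\kappa_j)$, with new constants $\kappa_j$ of sum zero. At a zero $T_0$ of $a_j$ we have $a_j'b_j=-1$, while \eqref{var} gives $\dot a_j=-\kappa_jb_j$. So this zero moves with velocity $-\kappa_jb_j(T_0)^2$. For $(\kappa_j)$ outside finitely many proper hyperplanes of $\{\sum\kappa_j=0\}$, coinciding zeros have distinct velocities. A small variation then separates them. Finally, by Step 1 we restore the transfer matrix with a small change of $K''$. This does not affect the zeros.
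\end{proof}

Next we reverse the free evolution at an arbitrarily small cost.

\begin{lemma}\label{cheap}
For each $\tau>0$ there are blocks of arbitrarily small cost whose transfer matrix is $(F(-\tau),\dots,F(-\tau))$.
\end{lemma}

\begin{proof}
We only use blocks with upper triangular transfer matrices and finite cost. They have two properties. First, the compression $K\to\rho^{-2}K(T/\rho)$ multiplies the cost and the off-diagonal entries by $\rho$, and leaves the diagonal entries unchanged. Second, when two such blocks are concatenated, the function $a_j$ of the second block is multiplied by the final value of $a_j$ in the first.

By the second property it suffices to obtain $F(-\tau)$ in one component, say the first, and $I$ in the others. Take a block with this transfer matrix and compress it by $\rho<1$. Place before and after it blocks with transfer matrices $(D,I,\dots,I)$, respectively $(D^{-1},I,\dots,I)$, where $D=\diag(\rho^{\frac12},\rho^{-\frac12})$. Since
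\[
D^{-1}F(-\rho\tau)D=F(-\tau),
\]
the total transfer matrix is the desired one. The middle block contributes $O(\rho^{\frac34})$ to the cost. Once $\rho$ is fixed, the two outer blocks can be compressed at will.
\end{proof}

We can now turn a solution of the Burgers equation
\begin{equation}
\p_\theta f+f\,\p_Yf=0,
\label{burg}
\end{equation}
in which $Z$ is a parameter, into a profile for the beam.

\begin{prop}\label{profile}
Let $f(\theta,Y,Z)$ be a smooth compactly supported solution of \eqref{burg} for $0\leq\theta\leq\theta_*$, and let $C_f=1+\|\p_Yf\|_{L^\infty}$. For each $\delta\in(0,1)$ there are a function $\tilde f\in C^\infty([0,\theta_*];\mathcal S_0)$ and a smooth trace free diagonal matrix $K$, periodic with some period $P$, with the following properties. The function
\[
G(T,\theta)=S(T)\tilde f(\theta)
\]
is $P$-periodic in $T$, and for all $\theta$ we have $\|\tilde f(\theta)-f(\theta)\|_{H^4}\leq\delta$ and
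\begin{equation}
\frac1P\int_0^P\|\p_\theta G+G\,\p_YG\|_{L^2}\,dT\leq\delta,\qquad
\frac1P\int_0^P\|\p_YG\|_{L^\infty}\,dT\leq C_f.
\label{avg}
\end{equation}
\end{prop}

\begin{proof}
We obtain $\tilde f$ by smoothly removing from $f$ the very low and the very high $Y$ frequencies. Then $\tilde f$ and $\p_\theta\tilde f$ approximate $f$ and $\p_\theta f$ in any Sobolev norm. So we can arrange that, besides the $H^4$ bound,
\[
\|\p_\theta\tilde f+\tilde f\p_Y\tilde f\|_{L^2}\leq\tfrac\delta2,\qquad\|\p_Y\tilde f\|_{L^\infty}\leq C_f-\tfrac12.
\]

For small $\tau$, one period of $K$ consists of the interval $[0,\tau]$, where $K=0$, followed by two copies of a block from Lemma~\ref{cheap} with transfer matrices $F(-\tau/2)$ and cost at most $\tau^2$. By (ii), each copy acts as the free evolution over the time $-\tau/2$, up to a sign. The two signs cancel, so $S(P)=I$.

As $\tau\to0$, on $[0,\tau]$ the functions $G,\p_\theta G$ converge uniformly to $\tilde f,\p_\theta\tilde f$ in every Sobolev norm. On $[\tau,P]$, by (i) and \eqref{meta}, both integrands in \eqref{avg} are $\lesssim1+\prod|a_j|^{-\frac12}$, uniformly in $\tau$. So this interval contributes $O(\tau)$ to the averages.
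\end{proof}

\section{The background wave}\label{sback}

From here on we write functions in the coordinates $(t,y,z)$, where $y=x_1-t$. The symbol $\p_t$ still denotes the derivative at fixed $x$. The derivative at fixed $(y,z)$ is $L=\p_t+\p_1$. Thus
\[
\p_y=\p_1,\qquad \Box=L^2-2L\p_y-\Delta_z.
\]
By $\p^\alpha$ we denote any space-time derivative. The aim of this section is to prove the following.

\begin{prop}\label{back}
Let $K$ be a smooth periodic trace free diagonal matrix. There is $z_0>0$ so that for large $R$ we can find smooth real functions $U,U_1,W$, Schwartz in $x$, and $\Phi=\Phi(t,z)$, with the following properties for $0\leq t\leq R$.

a) $\Box U=\p_1^2(U^2)-\p_1r_0$, where
\[
\|r_0(t)\|_{L^2}\lesssim R^{-10},\qquad\|U[t]\|_{\cH^4}\lesssim AR^{\frac12}.
\]

b) $U_1=LW$, and for all $\alpha$
\[
|\p^\alpha W|\lesssim A\langle y\rangle^{-\frac d2},\qquad|\p^\alpha(U-U_1)|\lesssim R^{-1-c}.
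\]

c) $|\p^\alpha\Phi|\lesssim R^{-1-c}$ for $|\alpha|\geq1$. In the region $|z|\leq z_0$, $|y-\Phi|\leq R^{-c}$ we have $|\p_yU|\lesssim R^{-1-c}$ and
\begin{equation}
\big|U-\Phi_t-\tfrac12A^2K(At)z\cdot z\big|\lesssim R^{-1-c}\,(A+|y-\Phi|).
\label{core}
\end{equation}
\end{prop}

We begin with the field generated by a single profile. Let $Q_j=z_j^2-|z|^2/d$, so that $\sum Q_j=0$. Given a real radial function $\psi\in C_0^\infty(\R^d\setminus\{0\})$ we set
\[
\phi_j(y,\cdot)=e^{iy\Delta_z/2}(z_j\psi),\qquad V_j=(-\Delta_z)^{-1}\p_y^2|\phi_j|^2,
\]
where $(-\Delta_z)^{-1}$ is the Newtonian potential.

\begin{lemma}\label{quad}
There are real numbers $\gamma_k$, independent of $j$, so that for $z$ near $0$, $|y|\leq1$ and any $m_0$,
\[
V_j(y,z)-V_j(y,0)=\sum_{k<m_0}\gamma_ky^k\,Q_j(z)+O(|y|^{m_0}).
\]
The function $\psi$ can be chosen so that $\gamma_0\neq0$.
\end{lemma}

\begin{proof}
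Each $y$ derivative of $\phi_j$ at $y=0$ is $z_j$ times a radial function supported in the support of $\psi$. Hence each Taylor coefficient of $\p_y^2|\phi_j|^2$ is $z_j^2$ times such a function, and involves only spherical harmonics of degree $0$ and $2$. Its potential is harmonic near the origin. There it must be a constant plus a multiple of $Q_j$. This gives the expansion.

With $h=z_1\psi$ we have $\p_y^2|\phi_1|^2=\frac12((\Delta h)^2-h\Delta^2h)$ at $y=0$. The function $H=Q_1|z|^{-d-2}$ is a multiple of $\p_{z_1}^2|z|^{2-d}$, and is harmonic on the support of $h$. Therefore $\gamma_0$ is a nonzero multiple of
\[
\int H\big((\Delta h)^2-h\Delta^2h\big)dz=-2\int(\nabla H\cdot\nabla h)\,\Delta h\,dz=2\int\nabla^2H(\nabla h,\nabla h)\,dz.
\]
Take $\psi=\psi_0(|z|)\cos(N|z|)$, with $\psi_0\not\equiv0$. Since $H$ is homogeneous of degree $-d$, the last expression equals
\[
2d(d+1)N^2\int H\,\frac{z_1^2}{|z|^2}\,\psi_0^2\sin^2(N|z|)\,dz+O(N).
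\]
On the unit sphere $\int Q_1z_1^2=\int Q_1^2>0$. So this is positive for large $N$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{back}]
{\bf Step 1. The amplitudes.} The beam will drift away from $y=0$ by $O(R^{-c})$. For this reason we superpose several profiles, so that the lenses do not depend on $y$ to a high order.

Fix an integer $m_0\geq2/c$. By the Vandermonde determinant there are numbers $p_1,\dots,p_{m_0}$ with
\[
\sum_mp_m=1,\qquad\sum_mp_mm^k=0\quad\text{for }0<k<m_0.
\]
For $1\leq j\leq d$ and $1\leq m\leq m_0$ choose distinct odd positive integers $\omega_{jm}$, and set
\[
\kappa_{jm}=(m\omega_{jm})^{\frac12},\qquad h_{jm}(z)=\phi_j(0,\kappa_{jm}z).
\]
Then $e^{iy\Delta_z/(2\omega_{jm})}h_{jm}=\phi_j(my,\kappa_{jm}z)$. With a large constant $C$ we define smooth positive periodic functions $\alpha_{jm}$ by
\[
2m^2\alpha_{jm}(T)^2=C+\frac{p_m\,k_j(T)}{2\gamma_0}.
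\]
Consider the field
\[
V(t,y,z)=2A^2\sum_{j,m}\alpha_{jm}(At)^2\,(-\Delta_z)^{-1}\p_y^2\,|\phi_j(my,\kappa_{jm}z)|^2.
\]
The potential in the $(j,m)$ term is $m^2\kappa_{jm}^{-2}V_j(my,\kappa_{jm}z)$. We apply Lemma~\ref{quad}. The constant $C$ drops out because $\sum Q_j=0$, and the positive powers of $y$ drop out by the choice of the $p_m$. Also $\sum k_jQ_j=Kz\cdot z$. Hence for a small $z_0$, for $|z|\leq z_0$ and for small $y$,
\begin{equation}
V(t,y,z)-V(t,y,0)=\tfrac12A^2K(At)z\cdot z+O(A^2|y|^{m_0}).
\label{V}
\end{equation}
We take $z_0$ so small that all the $h_{jm}$ vanish near $\{|z|\leq z_0\}$.

{\bf Step 2. The free wave.} For $\omega>0$ the function
\[
e^{i\omega(t+y/2)}\,e^{iy\Delta_z/(2\omega)}h
\]
solves the free wave equation. Let $\chi\in C_0^\infty(\R)$ equal $1$ on $[0,1]$, and let $\zeta_{jm}(t)=\chi(t/R)\alpha_{jm}(At)$. Expanding $\alpha_{jm}$ in a Fourier series and using $R^{-1}\leq A$ we obtain
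\begin{equation}
\|\tau^k\hat\zeta_{jm}\|_{L^1}\lesssim A^k,\qquad\|\hat\zeta_{jm}\|_{L^2}\lesssim R^{\frac12}.
\label{zeta}
\end{equation}
Let $\vartheta\in C_0^\infty(-\frac12,\frac12)$ equal $1$ near $0$. Writing $\omega=\omega_{jm}+\tau$, we define
\[
u_{jm}=\frac A{2\pi}\int\vartheta(\tau)\hat\zeta_{jm}(\tau)\,e^{i\omega(t+y/2)}\,e^{iy\Delta_z/(2\omega)}h_{jm}\,d\tau,\qquad U_1=2\,\mathrm{Re}\sum_{j,m}u_{jm}.
\]
The function $W$ is given by the same formula with an additional factor $(i\omega)^{-1}$ in the integral. Then $LW=U_1$.

The dispersive estimate for the Schr\"odinger equation and \eqref{zeta} give
\begin{equation}
\|\p^\alpha(L-i\omega_{jm})^ku_{jm}(t,y,\cdot)\|_{L^p_z}\lesssim A^{1+k}\langle y\rangle^{-d(\frac12-\frac1p)},\qquad2\leq p\leq\infty.
\label{disp}
\end{equation}
The bound for $W$ in part (b) is obtained in the same way.

If $\xi$ is the $z$ frequency, then the $y$ frequency of the integrand is $\eta=\frac\omega2-\frac{|\xi|^2}{2\omega}$, and $\p\eta/\p\omega\geq\frac12$. Changing variables from $\omega$ to $\eta$ we see that $u_{jm}(t)$ is a Schwartz function, and by Plancherel's theorem
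\begin{equation}
\|\p^\alpha U_1(t)\|_{L^2}\lesssim AR^{\frac12}.
\label{u1l2}
\end{equation}

We need two more properties, for $|y|\leq1$ and $0\leq t\leq R$. Freezing $\omega=\omega_{jm}$ in the factors which depend on $y$, and using \eqref{zeta} with $k=1$, we get
\begin{equation}
u_{jm}=Ae^{i\omega_{jm}(t+y/2)}\alpha_{jm}(At)\,\phi_j(my,\kappa_{jm}z)+O(A^2).
\label{freeze}
\end{equation}
This holds in every $H^k_z$, and it can be differentiated in $y$. Finally, for $|z|\leq z_0$ the integrand vanishes to infinite order at $y=0$. Therefore
\begin{equation}
|U_1|+|\p_yU_1|\lesssim A|y|^{m_0},\qquad|z|\leq z_0.
\label{flat}
\end{equation}

{\bf Step 3. The iterates.} We keep track of the harmonics in $t$, which are indexed by $\omega\in\mathbb Z$. Let $U_1^{(\omega_{jm})}=u_{jm}$ and $U_1^{(-\omega_{jm})}=\bar u_{jm}$, and let all other $U_1^{(\omega)}$ be zero. Let $\Box^{-1}$ be the forward solution operator. Let $\chi_1$ be a smooth function, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. For $k\geq2$ we define
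\[
U_k^{(\omega)}=\Box^{-1}\Big[\chi_1(t/R)\,\p_1^2\sum_{k'+k''=k}\ \sum_{\omega'+\omega''=\omega}U_{k'}^{(\omega')}U_{k''}^{(\omega'')}\Big].
\]
These are Schwartz functions of $x$. For a large integer $k_0$ we set
\[
U^{(\omega)}=\sum_{k\leq k_0}U_k^{(\omega)},\qquad U=\sum_\omega U^{(\omega)}.
\]
All sums are finite, and $U$ and $U^{(0)}$ are real. The function $U_k^{(\omega)}$ has parity $(-1)^k$ under $z\to-z$, and it vanishes unless $\omega\equiv k\pmod2$. In particular $U^{(0)}$ is even in $z$ and contains no term with $k=1$.

For a function $w$ attached to the harmonic $\omega$ we write $w=O_p(B)$ if
\[
\sup_{|t|\leq R}\|\p^\alpha(L-i\omega)^kw(t)\|_{L^p(\R^n)}\lesssim A^kB\qquad\text{for all }\alpha,k.
\]
Such bounds multiply according to H\"older's inequality, the harmonics being added. They are preserved by the factor $\chi_1(t/R)$. By Sobolev embeddings they persist when $p$ is increased. From \eqref{disp} we have
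\[
U_1^{(\omega)}=O_p(A),\qquad p>2+\frac2d.
\]

For the Littlewood-Paley projection $\Pi_\nu$ to frequency $\nu$, the dispersive estimate for the wave equation (see \cite{GV}) reads
\[
\|e^{it|D|}\Pi_\nu\|_{L^{p'}\to L^p}\lesssim\nu^{n(1-\frac2p)}\langle\nu t\rangle^{-d(\frac12-\frac1p)},\qquad 2\leq p\leq\infty.
\]
Summing over dyadic $\nu$ we obtain, for $2\leq p<\infty$,
\[
\|\p_1|D|^{-1}\sin(t|D|)w\|_{L^p}\lesssim\langle t\rangle^{-d(\frac12-\frac1p)}\|w\|_{W^{n+1,p'}},
\]
the case $p=2$ being trivial. The operators $\p^\alpha$ and $L-i\omega$ commute with $\Box^{-1}$. So by Duhamel's formula, $w=O_{p'}(B)$ implies
\begin{equation}
\Box^{-1}[\chi_1(t/R)\,\p_1^2w]=O_p\Big(B\int_0^{2R}\langle t\rangle^{-d(\frac12-\frac1p)}dt\Big).
\label{duh}
\end{equation}
With $p=3$ this gives by induction
\begin{equation}
U_k^{(\omega)}=O_3(A\,\Theta^{k-1}),\qquad\Theta=AR^{\frac{7-n}6},
\label{iter}
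\end{equation}
and $\Theta$ is a negative power of $R$. We claim that
\begin{equation}
U_k^{(\omega)}=O_4(R^{-1-c}),\qquad k\geq2.
\label{small}
\end{equation}
If $n=4,5$, then $A\Theta=A^2R^{2\beta_n-1}$, and we use \eqref{par1}. If $n=6$ and $k\geq3$, we use $A\Theta^2=A^3R^{\frac13}\leq A^2$. If $n=6$ and $k=2$, we apply \eqref{duh} with $p=4$. Then the integral converges and $U_1^{(\omega)}=O_{8/3}(A)$, so $U_2^{(\omega)}=O_4(A^2)$. This proves \eqref{small}, and with it part (b).

By \eqref{iter}, the product of two iterates of orders $k',k''$ is $O_2(A^2\Theta^{k'+k''-2})$. Hence \eqref{duh} with $p=2$ gives $U_k^{(\omega)}=O_2(RA^2)$ for $k\geq2$. Together with \eqref{u1l2} this yields the $\cH^4$ bound in (a). For $t\geq0$, the error $r_0$ is $\p_1$ applied to the sum of the products with $k',k''\leq k_0<k'+k''$. Each of them is $O_2(R^{-10})$ if $k_0$ is large enough. This proves (a).

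{\bf Step 4. The zero harmonic.} For $0\leq t\leq R$, up to an error $O_4(R^{-10})$,
\[
(L^2-2L\p_y-\Delta_z)U^{(0)}=\p_y^2\sum_\omega U^{(\omega)}U^{(-\omega)}.
\]
By \eqref{small}, the terms on the left which contain $L$ are $O_4(AR^{-1-c})$. So are the products on the right in which some factor has order $k\geq2$. Thus
\[
-\Delta_zU^{(0)}=2\,\p_y^2\sum_{j,m}|u_{jm}|^2+O_4(AR^{-1-c}).
\]
We restrict this to a fixed $y$ with $|y|\leq1$, using the Sobolev embedding in $y$, and insert \eqref{freeze}. Since $A^3\leq AR^{-1-c}$, we obtain for every $k$
\[
\|\Delta_z(U^{(0)}-V)(t,y,\cdot)\|_{W^{k,4}(\R^d)}\lesssim AR^{-1-c}.
\]
Both $U^{(0)}$ and $V$ are Newtonian potentials of Schwartz functions of $z$. So the Calder\'on-Zygmund inequality and the Sobolev embedding give
\[
|\nabla_z^2(U^{(0)}-V)|\lesssim AR^{-1-c}.
\]
Both functions are even in $z$, hence their gradients vanish at $z=0$. Using \eqref{V} and $cm_0\geq2$, we conclude that for $|z|\leq z_0$ and $|y|\lesssim R^{-c}$,
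\begin{equation}
U^{(0)}(t,y,z)-U^{(0)}(t,y,0)=\tfrac12A^2K(At)z\cdot z+O(AR^{-1-c}).
\label{mean}
\end{equation}

{\bf Step 5. The shift.} It remains to absorb into $\Phi$ the value $U^{(0)}(t,y,0)$ and the oscillating harmonics. Define $y_0(t)$ and the real function $B$ by
\[
y_0'=U^{(0)}(t,y_0,0),\quad y_0(0)=0,\qquad\qquad B=\sum_{2\leq k\leq k_0}\ \sum_{\omega\neq0}\frac{U_k^{(\omega)}}{i\omega},
\]
and set
\[
\Phi(t,z)=y_0(t)+B(t,y_0(t),z).
\]
By \eqref{small} we have $|y_0|\lesssim R^{-c}$ and $|\Phi-y_0|\lesssim R^{-1-c}$, and all derivatives of $\Phi$ are $O(R^{-1-c})$. Also
\[
LB=U-U_1-U^{(0)}+O(AR^{-1-c}),\qquad y_0'\,\p_yB=O(AR^{-1-c}).
\]
Consequently
\[
(U-U_1)(t,y_0,z)-\Phi_t=U^{(0)}(t,y_0,z)-U^{(0)}(t,y_0,0)+O(AR^{-1-c}).
\]
To the right hand side we apply \eqref{mean}. Replacing $y_0$ by $y$ on the left produces an error $O(R^{-1-c}|y-y_0|)$, and $|y-y_0|\lesssim|y-\Phi|+A$. In the region of part (c) we have $|y|\lesssim R^{-c}$, so by \eqref{flat} both $U_1$ and $\p_yU_1$ are $O(AR^{-2})$. This proves (c).
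\end{proof}

\section{The trapped beam}\label{sbeam}

Let $f$ be as in Proposition~\ref{profile}, with $\theta_*<1$, and let $\delta\in(0,1)$. We take $K$ and $G$ from that proposition, and then $U$ and $\Phi$ from Proposition~\ref{back}. On the time interval $I=[0,\theta_*R]$ we define
\[
v=\frac1{R\l}\,G\Big(At,\ \frac tR,\ \l(y-\Phi(t,z)),\ \frac z\ell\Big),\qquad\cU=U+v.
\]
The four arguments of $G$ are denoted by $T,\theta,Y,Z$. Note that at each time
\[
\|v\|_{L^2(dx)}=\cN\|G\|_{L^2(dYdZ)},\qquad |v|\lesssim(R\l)^{-1}.
\]

\begin{prop}\label{approx}
For large $R$ we have $\Box\cU=\p_1^2(\cU^2)-\p_1r$ on $I$, with
\begin{equation}
\|r\|_{L^1(I;L^2)}\leq3\delta\cN,\qquad\|\p_tv\|_{L^1(I;L^\infty)}\leq2C_f.
\label{res}
\end{equation}
Furthermore,
\begin{equation}
\|\cU[t]\|_{\cH^s}\lesssim\cN\l^s,\qquad\|\cU[0]\|_{\cH^s}\leq C_0\,\cN\l^s,
\label{size}
\end{equation}
where $C_0$ depends only on $f(0)$, $n$ and $s$.
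\end{prop}

\begin{proof}
By periodicity, $G$ and $\p_Y^{-1}G$ are bounded in the Schwartz space, together with all their $T$ and $\theta$ derivatives. We can take $r=r_0+r_1$, where
\[
r_1=2Lv+\p_y^{-1}(\Delta_z-L^2)v+\p_y(2Uv+v^2).
\]
The contribution of $r_0$ to \eqref{res} is $o(\cN)$ by \eqref{par1}. Let $\mathcal D=A\p_T+R^{-1}\p_\theta$. Using $\l\ell^2=A^{-1}$ we compute
\begin{align*}
R\l\,Lv&=\mathcal DG-\l\Phi_t\,\p_YG,\\
R\l\,\p_y^{-1}\Delta_zv&=A\,\p_Y^{-1}\Delta_ZG-2\ell^{-1}\nabla\Phi\cdot\nabla_ZG-\Delta\Phi\,G+\l|\nabla\Phi|^2\p_YG,\\
R\l\,\p_y^{-1}L^2v&=\l^{-1}\p_Y^{-1}\mathcal D^2G-\Phi_{tt}G-2\Phi_t\,\mathcal DG+\l\Phi_t^2\,\p_YG,\\
R\l\,\p_y(2Uv+v^2)&=2\l U\,\p_YG+2\,\p_yU\,G+2R^{-1}G\,\p_YG.
\end{align*}
By Proposition~\ref{back}(c) and \eqref{par1}, the last three terms in the second line and all the terms in the third line are $O(R^{-1-\frac c2})$ in $L^2(dYdZ)$. The equation \eqref{parax} gives
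\[
2A\p_TG+A\p_Y^{-1}\Delta_ZG=-\l A^2(Kz\cdot z)\,\p_YG.
\]
Hence, up to an $O(R^{-1-\frac c2})$ error in $L^2(dYdZ)$,
\[
R\l\,r_1=\frac2R(\p_\theta G+G\p_YG)+2\l\big(U-\Phi_t-\tfrac12A^2Kz\cdot z\big)\p_YG+2\,\p_yU\,G.
\]

Consider the last two terms. If $|Y|,|Z|\leq R^{c'/2}$, then we are in the region of Proposition~\ref{back}(c). There their coefficients are bounded by a multiple of
\[
R^{-1-c}(\l A+|Y|)=R^{-1-c}(\ell^{-2}+|Y|)\lesssim R^{-1-\frac c2}\langle Y\rangle.
\]
Elsewhere the coefficients are $O(R\langle Z\rangle^2)$, and the rapid decay of $G$ gains any power of $R$. We conclude that
\[
\|r_1(t)\|_{L^2}\leq\frac\cN R\Big(2\|(\p_\theta G+G\p_YG)(At,t/R)\|_{L^2}+o(1)\Big).
\]
Also, since $\p_t=L-\p_y$,
\[
\|\p_tv(t)\|_{L^\infty}\leq\frac1R\Big(\|\p_YG(At,t/R)\|_{L^\infty}+o(1)\Big).
\]
The two norms on the right are continuous functions of $(T,\theta)$, periodic in $T$, and $AR\to\infty$. So in the time integrals they can be replaced by their $T$ averages, with an $o(1)$ error. Then \eqref{res} follows from \eqref{avg}.

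Each $t$ or $x_1$ derivative of $v$ yields a factor $\l$, while each $z$ derivative yields a factor $o(\l)$. Thus for $|\alpha|\leq4$
\[
\|\p^\alpha v(t)\|_{L^2}\leq\cN\l^{|\alpha|}\big(\|G(At,t/R)\|_{H^4}+o(1)\big).
\]
At $t=0$ we have $\|G\|_{H^4}\leq\|f(0)\|_{H^4}+1$. Now \eqref{size} follows by interpolation, since $s<4$ and $\|U[t]\|_{\cH^s}=o(\cN\l^s)$ by \eqref{par2}.
\end{proof}

\section{A weighted energy estimate}\label{sen}

The usual energy estimates cannot be used to compare a solution with $\cU$. They involve the $L^1L^\infty$ norm of $\p U_1$, which has size $AR\gg1$. We remove this term by using the oscillation of $U_1$ along $L$.

\begin{prop}\label{stab}
There is a constant $C_2$, depending only on $C_f$, with the following property. Suppose that $C_2\delta\leq\frac12$, let $C_1>0$, and let $R$ be large enough. Then every $\cH^s$ solution $u$ of \eqref{eq} on $I$ with
\[
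u[0]=\cU[0],\qquad\|u\|_{L^\infty(I;\dot H^s)}\leq C_1\cN\l^s
\]
satisfies
\[
\|u-\cU\|_{L^\infty(I;L^2)}\leq C_2\delta\,\cN.
\]
\end{prop}

\begin{proof}
Let $w=u-\cU$, which is continuous in time with values in $L^2$. By a continuity argument we may assume that $\|w(t)\|_{L^2}\leq\cN$. By \eqref{size}, \eqref{par2} and interpolation we then have
\begin{equation}
\|w\|_{H^s}\lesssim\cN\l^s=o(1),\qquad\|w\|_{L^\infty}\lesssim\cN\l^{\frac n2}=o(1).
\label{apriori}
\end{equation}
We also note that $|\cU|\lesssim A$.

{\bf Step 1. The energy identity.} Let $\mathcal F=2\,\cU w+w^2$, and let $E$ solve
\[
\Box E=\p_1\mathcal F+r,\qquad E[0]=0.
\]
Then $\p_1E$ and $w$ solve the same linear Cauchy problem, so $\p_1E=w$. Since $s>2$, the source belongs to $L^\infty H^1$. Hence $E[\cdot]\in C\cH^2$ and $E_{tt}\in L^\infty L^2$, which justifies the computations below. The density
\[
\mathcal E=\tfrac12(E_t^2+|\nabla E|^2)+\cU w^2+\tfrac13w^3
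\]
equals $(\frac12+o(1))|\nabla_{t,x}E|^2$, and satisfies
\[
\p_t\mathcal E=\nabla\cdot(E_t\nabla E)+\p_1(E_t\mathcal F)+\cU_t\,w^2+rE_t.
\]
So for any smooth weight $\Psi$ which is bounded together with its derivatives,
\[
\frac d{dt}\int e^\Psi\mathcal E\,dx=\int e^\Psi(\mathcal B+rE_t)\,dx,
\]
where
\[
\mathcal B=\Psi_t\,\mathcal E-E_t\nabla E\cdot\nabla\Psi-\p_1\Psi\,E_t\mathcal F+\cU_tw^2.
\]
We denote $\bp E=(LE,\nabla_zE)$, and substitute $E_t=LE-w$ and $\Psi_t=L\Psi-\p_1\Psi$. This gives
\begin{align}
\mathcal E={}&w^2-w\,LE+\tfrac12|\bp E|^2+\cU w^2+\tfrac13w^3,\label{E}\\
\mathcal B={}&L\Psi\,\mathcal E+\cU_tw^2-E_t\,\nabla_zE\cdot\nabla_z\Psi\notag\\
&-\p_1\Psi\big(\tfrac12|\bp E|^2-\cU w^2-\tfrac23w^3+\mathcal F\,LE\big).\label{B}
\end{align}

{\bf Step 2. The weight.} Let $\rho(y)=\langle y\rangle^{-\frac d2}$, which is integrable since $d\geq3$. Let $\kappa=R^{1+c'}A^2$. By \eqref{par1},
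\[
A=o(\kappa),\qquad\kappa=o(1),\qquad A^2\kappa^{-1}=o(R^{-1}).
\]
We choose
\[
\Psi=\kappa\int_0^y\rho(y')\,dy'-\p_tW-\kappa\rho\,W.
\]
Then $\Psi=o(1)$ uniformly, and by Proposition~\ref{back}(b)
\[
L\Psi=-\p_tU_1-\kappa\rho\,U_1,\qquad|L\Psi|+|\nabla_z\Psi|+|\p_1\Psi-\kappa\rho|\lesssim A\rho.
\]
In view of \eqref{E}, the leading coefficient of $w^2$ in \eqref{B} is
\[
L\Psi+\cU_t+\kappa\rho\,\cU=\p_t(\cU-U_1)+\kappa\rho\,(\cU-U_1)=\p_tv+o(R^{-1}).
\]
Apart from this term and from $-\frac12\kappa\rho|\bp E|^2$, all terms in \eqref{B} are bounded by a multiple of
\[
\rho\big(A|\bp E|^2+A|w||\bp E|+\kappa w^2|\bp E|+A^2w^2+\kappa|w|^3\big).
\]
By the Cauchy-Schwarz inequality and $|w|\leq1$ we obtain
\begin{equation}
\mathcal B\leq-\tfrac14\kappa\rho|\bp E|^2+\big(|\p_tv|+o(R^{-1})\big)w^2+O(\kappa\rho|w|^3).
\label{B2}
\end{equation}

{\bf Step 3. The cubic term.} We claim that at each time
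\begin{equation}
\kappa\int\rho|w|^3dx\leq o(R^{-1})\int w^2dx+o(1)\,\kappa\int\rho|\nabla_zE|^2dx.
\label{cubic}
\end{equation}

{\bf Case 1}, $n=4$. Here $\beta>\frac34$ and $c'\leq\frac1{16}$. By \eqref{apriori},
\[
\kappa\|w\|_{L^\infty}\lesssim\kappa R^{-1}\l^{\frac12}\ell^{\frac32}\leq R^{c'}A^{\frac32}=o(R^{-1}),
\]
which suffices.

{\bf Case 2}, $n=5,6$. Let $w=\sum_{\nu\geq1}w_\nu$ be an inhomogeneous Littlewood-Paley decomposition in the variable $y$ alone. Then $w_\nu$ is the convolution in $y$ of $E$ with a kernel bounded by a multiple of $\nu^2\langle\nu y\rangle^{-10}$. We also have $\rho(y)\lesssim\rho(y')\langle y-y'\rangle^{\frac d2}$. So the Sobolev embedding in $z$ gives
\[
\|\rho^{\frac12}w_\nu\|_{L^2_yL_z^{2d/(d-2)}}\lesssim\nu\,\|\rho^{\frac12}\nabla_zE\|_{L^2}.
\]
On the other hand $d\geq4$, so $H^{\frac d2-2}(\R^d)\subset L^{\frac d2}(\R^d)$. With Bernstein's inequality in $y$ this yields
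\[
\|w_\nu\|_{L^\infty_yL^{d/2}_z}\lesssim\nu^{\frac12+\frac d2-2-s}\|w\|_{H^s}=\nu^{-2-\sigma}\|w\|_{H^s}.
\]
By H\"older's inequality,
\[
\int\rho|w_\nu|^3dx\lesssim\nu^{-\sigma}\|w\|_{H^s}\int\rho|\nabla_zE|^2dx.
\]
We take cube roots, sum over $\nu$ and use \eqref{apriori}. This proves \eqref{cubic}.

{\bf Step 4. Conclusion.} Let $\mathbf E=\int e^\Psi\mathcal E\,dx$. By \eqref{B2} and \eqref{cubic}, for large $R$ we have
\[
\mathbf E'\leq4\big(\|\p_tv\|_{L^\infty}+R^{-1}\big)\mathbf E+4\|r\|_{L^2}\,\mathbf E^{\frac12},\qquad\mathbf E(0)=0.
\]
Gronwall's inequality and \eqref{res} now give
\[
\|w\|_{L^2}\leq2\,\mathbf E^{\frac12}\leq12\,e^{4C_f+2}\,\delta\,\cN.
\]
So we take $C_2=12e^{4C_f+2}$. Since $C_2\delta\leq\frac12$, the continuity argument closes.
\end{proof}

\section{Proof of Theorem~\ref{main}}

Let $\cA_\epsilon$ be the set of data in $\cH^s$ for which \eqref{eq} has an $\cH^s$ solution on $[0,\epsilon]$ with $\|u[\cdot]\|_{L^\infty\cH^s}\leq\epsilon^{-1}$. These sets are translation invariant, and they increase as $\epsilon$ decreases.

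They are also weakly sequentially closed. Indeed, a sequence of such solutions has a subsequence which converges weak-$*$, and strongly in $C([0,\epsilon];L^2_{loc})$. This allows us to pass to the limit in \eqref{eq}. The data pass to the limit too, because the functions $u[\cdot]$ are uniformly Lipschitz with values in $\cH^{s-1}$.

\medskip
{\bf Proof of (a).} Since $\cA_\epsilon$ is closed and $C_0^\infty\times C_0^\infty$ is dense in $\cH^s$, it suffices to find data of norm at most $\epsilon/2$ which do not belong to $\cA_\epsilon$.

Let $f$ solve \eqref{burg} with $f(0)=\varphi(Y)\chi(Z)$. Here $\varphi,\chi\in C_0^\infty$ are chosen so that $\min\varphi'=-1$, $0\leq\chi\leq1$, and $\chi=1$ on the unit ball. Then $f$ is smooth and compactly supported for $0\leq\theta<1$, with a conserved $L^2$ norm. For $|Z|\leq1$ we have $\|\p_Yf(\theta,\cdot,Z)\|_{L^\infty}\geq(1-\theta)^{-1}$. As $s>\frac32$, the Sobolev embedding in $Y$ shows that
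\[
\||D_Y|^sf(\theta)\|_{L^2}\to\infty\qquad\text{as }\theta\to1.
\]
Let $C_0$ be the constant in \eqref{size}, and let $C_1=2C_0\epsilon^{-2}$. We choose $\theta_*<1$ and $\Lambda\geq1$ so that
\begin{equation}
\big\||D_Y|^s\,1_{\{|D_Y|\leq\Lambda\}}f(\theta_*)\big\|_{L^2}\geq C_1+2.
\label{big}
\end{equation}
This determines $C_f$ and $C_2$. Next we choose $\delta$ with $\Lambda^s(1+C_2)\delta\leq\frac12$, and construct $\cU$ as in Section~\ref{sbeam}.

The equation \eqref{eq} is invariant under the scaling $u^\mu(t,x)=u(\mu t,\mu x)$. For $\mu\geq1$ we have
\[
\|u^\mu[0]\|_{\cH^s}\leq\mu^\sigma\|u[0]\|_{\cH^s},\qquad\|u^\mu(t)\|_{\dot H^s}=\mu^\sigma\|u(\mu t)\|_{\dot H^s}.
\]
We define $\mu$ by
\[
\mu^\sigma\,C_0\,\cN\l^s=\frac\epsilon2.
\]
By \eqref{par2} we have $\mu/R\to\infty$, and by \eqref{size} the data $\cU^\mu[0]$ have norm at most $\epsilon/2$. We claim that for large $R$ they do not belong to $\cA_\epsilon$.

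Suppose that they do. Undoing the scaling we obtain an $\cH^s$ solution $u$ on $[0,\epsilon\mu]\supset I$, with $u[0]=\cU[0]$ and
\begin{equation}
\|u(t)\|_{\dot H^s}\leq\mu^{-\sigma}\epsilon^{-1}=C_1\cN\l^s\qquad\text{for all }t\in I.
\label{hyp}
\end{equation}
So Proposition~\ref{stab} applies. Let $t_*$ be the largest multiple of $P/A$ in $I$. Then $t_*/R\to\theta_*$, and $G(At_*,\theta)=\tilde f(\theta)$. The multiplier
\[
\mathcal M=|D_1|^s\,1_{\{|D_1|\leq\Lambda\l\}}
\]
acts only in $x_1$, so it commutes with the shift by $\Phi$. By \eqref{big}, \eqref{par2} and Proposition~\ref{stab}, respectively, at time $t_*$ we have
\begin{align*}
\|\mathcal Mv\|_{L^2}&\geq\big(C_1+2-\Lambda^s\delta-o(1)\big)\,\cN\l^s,\\
\|\mathcal MU\|_{L^2}&=o(\cN\l^s),\\
\|\mathcal M(u-\cU)\|_{L^2}&\leq\Lambda^sC_2\delta\,\cN\l^s.
\end{align*}
Hence $\|u(t_*)\|_{\dot H^s}\geq(C_1+1)\cN\l^s$ for large $R$. This contradicts \eqref{hyp}, and part (a) is proved.

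\medskip
{\bf Proof of (b).} The set in question is the union of the closed sets $\cA_{1/k}$, $k\geq1$. So it suffices to show that $\cA_\epsilon$ has empty interior. Suppose that it contains a closed ball with center $\mathbf u$ and radius $\epsilon'$, where $0<\epsilon'\leq\epsilon$. By (a) there are data $\mathbf w\notin\cA_{\epsilon'}$ with $\|\mathbf w\|_{\cH^s}\leq\epsilon'$. For every $X\in\R^n$ we have $\mathbf u+\mathbf w(\cdot-X)\in\cA_\epsilon$. By translation invariance,
\[
\mathbf u(\cdot+X)+\mathbf w\in\cA_\epsilon.
\]
As $|X|\to\infty$ these data converge weakly to $\mathbf w$. Therefore $\mathbf w\in\cA_\epsilon\subset\cA_{\epsilon'}$, which is a contradiction. The last assertion in (b) follows from Baire's theorem. \qed

\end{document}
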